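\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.6cm,right=2.6cm,top=2.7cm,bottom=2.7cm]{geometry}
\usepackage{hyperref,cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Fast controls with data of arbitrary size]{Optimal cost of fast controls for a defocusing KdV system with data of arbitrary size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

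\begin{abstract}
We determine the order of the cost of fast controls for the KdV equation with a defocusing cubic term, using one right Neumann boundary control. There is no restriction on the length $L$ of the interval or on the size of the data. Although the cost for the linearized system is at best of order $e^{c/\sqrt T}$, we show that every initial state in $L^2(0,L)$ can be driven to rest in time $T$ by a control of norm at most $CL/\sqrt T$, with $C$ independent of the state. This bound is optimal, and any other target $y_1$ is reached at an extra cost of at most $\|y_1\|_{L^2}$. For the Gardner and modified KdV equations, the order $T^{-1/2}$ is attained by each nonconstant datum, even after its amplitude is reduced by an exponentially small factor.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We ask how large a boundary control must be in order to steer a nonlinear Korteweg--de Vries (KdV) system in a short time, when the data are not small. For $L>0$ and $T>0$, we consider
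\be\label{sys}
\left\{\begin{array}{cl}
y_t+y_{xxx}+f(y)_x=0 & \mbox{ in } (0,T)\times(0,L),\\[6pt]
y(\cdot,0)=y(\cdot,L)=0 & \mbox{ in } (0,T),\\[6pt]
y_x(\cdot,L)=u & \mbox{ in } (0,T),\\[6pt]
y(0,\cdot)=y_0 & \mbox{ in } (0,L),
\end{array}\right.
\ee
with a real initial state $y_0\in L^2(0,L)$ and a real control $u\in L^2(0,T)$. Throughout, the flux satisfies
\be\label{hyp}
f\in C^2(\mR),\qquad f(0)=0,\qquad \lim_{|s|\to\infty}\frac{f''(s)}{s}=-6\beta\quad\mbox{for some }\beta>0,
\ee
so that $f(s)\sim-\beta s^3$ at infinity. The main examples are the defocusing modified KdV equation and the Gardner equation
\be\label{gardner}
y_t+y_x+y_{xxx}+yy_x-3\beta y^2y_x=0,
\ee
which is the usual next order correction to the KdV equation. Assumption \eqref{hyp} also allows fluxes which agree with the KdV flux $s+s^2/2$ on an arbitrarily large bounded interval.

The linearization of \eqref{gardner} at zero is $y_t+y_x+y_{xxx}=0$. Rosier \cite{Rosier97} showed that it is exactly controllable with the boundary conditions of \eqref{sys} if and only if $L$ lies outside a discrete set of critical lengths. For the nonlinear KdV equation at those lengths, we refer to \cite{CC09,Cerpa14,CKN24,ZL26}. For non-critical lengths, Nguyen \cite{Nguyen26} recently proved that the cost of fast controls of the linear system lies between two quantities of the form $Ce^{c/\sqrt T}$. Lissy \cite{Lissy14} had obtained bounds of this type for other boundary conditions. Nguyen also extended his bounds to the nonlinear KdV equation, for data below a threshold which depends on $T$.

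A perturbative result of this kind does not describe what happens to a \emph{fixed} datum as $T\to0$. It does not even say whether the cost stays finite. The global results known to us for equations of KdV type use an interior control. Chapouly \cite{Chapouly09} combines one with boundary controls to obtain global controllability in small time. The results of \cite{RZ06,LRZ10} concern stabilization and controllability in large time. With the Neumann control alone, the KdV equation itself has an obstruction. Zhuo and Liu \cite[Lemma 3.1]{ZL26} showed that no Dirichlet eigenvalue of $-\partial_x^2-y/6$ can cross $1/4$ along a trajectory. This excludes global controllability, and it excludes local null controllability when $L$ is a multiple of $2\pi$.

We show that a defocusing cubic term, however small, removes this obstruction, and we find the order of the resulting cost. Denote
$$
X_T=C([0,T];L^2(0,L))\cap L^2((0,T);H^1_0(0,L)),
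$$
with the norm $\|y\|_{X_T}=\sup_t\|y(t)\|_{L^2}+\|y\|_{L^2(H^1)}$. System \eqref{sys} has a unique solution in $X_T$ (\Cref{lem-NL}). For $y_0,y_1\in L^2(0,L)$, the cost of the transfer from $y_0$ to $y_1$ is
$$
\cC(T;y_0,y_1)=\inf\Big\{\|u\|_{L^2(0,T)};\ \mbox{the solution of \eqref{sys} satisfies } y(T,\cdot)=y_1\Big\}.
$$
Here is our first result.

\begin{theorem}\label{thm1}
Let $L>0$ and assume \eqref{hyp}. There is $T_0>0$, depending only on $f$ and $L$, such that the following assertions hold.
\begin{itemize}
\item[a)] Let $0<T\le T_0$. For all $y_0,y_1\in L^2(0,L)$, there is $u\in L^2(0,T)$ such that the solution of \eqref{sys} satisfies $y(T,\cdot)=y_1$, and
\be\label{thm1-up}
\|u\|_{L^2(0,T)}^2\le\|y_1\|_{L^2(0,L)}^2+C_*\frac{L^2}{\beta T}.
\ee
\item[b)] Let $0<T\le T_0$. There is $y_0\in C_c^\infty(0,L)$, depending on $T$, such that
\be\label{thm1-low}
\cC(T;y_0,0)^2\ge c_*\frac{L^2}{\beta T}.
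\ee
\item[c)] For every fixed pair $y_0\ne y_1$ in $L^2(0,L)$, one has $\liminf_{T\to0}T^{1/4}\,\cC(T;y_0,y_1)>0$.
\end{itemize}
Here $c_*$ and $C_*$ are absolute positive constants.
\end{theorem}

The right-hand side of \eqref{thm1-up} does not depend on $y_0$. A single ball of controls therefore brings the whole of $L^2(0,L)$ to rest in time $T$. By Assertion b), the least radius of such a ball is comparable to $L/\sqrt{\beta T}$. For $T>T_0$, one can take $u=0$ until time $T-T_0$. Hence \eqref{sys} is globally exactly controllable in every positive time and for every length, critical or not.

The second result shows that, for polynomial fluxes, the order $T^{-1/2}$ is not an effect of large data.

\begin{theorem}\label{thm2}
Let $L>0$, let $f$ be a polynomial satisfying \eqref{hyp}, and let $\varphi\in L^2(0,L)$ be nonconstant. There are $c>0$ and $T_1>0$, depending only on $f$, $L$, and $\varphi$, such that
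\be\label{thm2-cl}
\frac{c}{\sqrt T}\le\cC(T;\eps\varphi,0)\le\frac{C_*^{1/2}L}{\sqrt{\beta T}}\qquad\mbox{for } 0<T\le T_1\ \mbox{ and }\ e^{-c/\sqrt T}\le\eps\le1.
\ee
\end{theorem}

Thus the order of the cost does not depend on the amplitude of the datum, down to exponentially small amplitudes. In particular, a lower bound $\cC(T;y_0,0)\ge e^{c/\sqrt T}\|y_0\|_{L^2}$, as predicted by the linear theory of \cite{Nguyen26}, can hold for \eqref{gardner} only when $\|y_0\|_{L^2}\le CT^{-1/2}e^{-c/\sqrt T}$.

Our theorems do not cover the quadratic KdV flux $\beta=0$, for which Assertion a) is false by \cite{ZL26}, nor the focusing sign. We do not determine the best constants.

We now describe the proofs. The upper bound does not use integrability. We first apply a \emph{constant} control of size $A^2$, where $A^2$ is a multiple of $L/T$. The corresponding stationary state $Y$ is a plateau of height $A$ with two boundary layers. The key point is that $Y$ attracts all solutions, uniformly in the initial datum and with an error exponentially small in $A$. On the plateau, the nonlinearity transports perturbations towards $x=0$ at a speed of order $A^2$. The difficulty comes from the layers, where the terms of the wrong sign are as large as the dissipative ones. We control them, for perturbations of any size, by a Hardy inequality whose ground state is $Y$ itself (\Cref{lem-Y}).

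The state $Y$ is symmetric, and the equation is invariant under $(t,x)\mapsto(T-t,L-x)$. Every target can therefore be reached from an exponentially small neighborhood of $Y$. The linearized system at $Y$ is stable in both time directions, which lets us close the remaining gap exactly.

Several of these ideas have antecedents. Passing through a large reference state is the principle of Coron's return method \cite{Coron07}; for the Burgers equation with boundary layers, see \cite{GG07,Marbach14}. Exponential weights go back to Kato \cite{Kato83}. They were used for linear KdV systems with a strong drift by Glass and Guerrero \cite{GG09} and by Loyola \cite{Loyola26}, and weighted estimates near the modified KdV kink appear in \cite{MV03}. Deducing controllability from forward and backward stability is Russell's principle \cite{Russell78}.

The lower bound in \Cref{thm2} uses the Lax pair of \cite{AKNS74} and its compatibility around a space-time rectangle, as in Fokas's global relation \cite{Fokas02}. Lax operators were applied to KdV control problems in \cite{ZL26} to obtain qualitative obstructions. Here we bound the growth in the spectral parameter of the transfer matrices in time. If $\sqrt T\|u\|_{L^2}$ is small, this growth is too slow to remove the Fourier content of the datum.

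\Cref{sect-pre} collects the facts on well-posedness that we need; they are proved in the appendix. The state $Y$ is studied in \Cref{sect-Y}. \Cref{sect-thm1,sect-thm2} contain the proofs of the two theorems.

\section{Preliminaries}\label{sect-pre}

The change of unknown $y\mapsto\sqrt{\beta/2}\,y$ multiplies states and controls by the same factor and replaces $\beta$ by $2$. \emph{From now on, we assume that $\beta=2$.}

Set $Q_T=(0,T)\times(0,L)$, and let $g\in L^2(Q_T)$ and $u,v\in L^2(0,T)$. We say that $y\in X_T$ is a solution of
\be\label{lin}
y_t+y_{xxx}+g_x=0
\ee
with \emph{control} $u=y_x(\cdot,L)$ and \emph{output} $v=y_x(\cdot,0)$ if
\be\label{weak}
\Big[\int_0^Ly\psi\,dx\Big]_0^T=\iint_{Q_T}\big(y(\psi_t+\psi_{xxx})+g\psi_x\big)+\int_0^T\big(u\,\psi_x(t,L)-v\,\psi_x(t,0)\big)\,dt
\ee
for all $\psi\in C^1([0,T];L^2)\cap C([0,T];H^3\cap H^1_0)$.

Solutions on adjacent time intervals can be concatenated. The definition is also invariant under \emph{reversal}: the function $y(T-t,L-x)$ solves \eqref{lin} with the source $g(T-t,L-x)$, the control $-v(T-\cdot)$, and the output $-u(T-\cdot)$.

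\begin{lemma}\label{lem-lin}
Given $y_0\in L^2(0,L)$, $u\in L^2(0,T)$, and $g\in L^2(Q_T)$, there is a unique pair $(y,v)$ such that $y(0,\cdot)=y_0$ and $y$ solves \eqref{lin} with control $u$ and output $v$. It satisfies
\be\label{lin-est}
\|y\|_{X_T}+\|v\|_{L^2}\le C_L\big(\|y_0\|_{L^2}+\|u\|_{L^2}+\|g\|_{L^2(Q_T)}\big).
\ee
For $w\in C^3([0,L])$, the function $t\mapsto\int_0^Lwy^2$ is absolutely continuous, and
\be\label{mult}
\frac{d}{dt}\int_0^Lwy^2+w(0)v^2+\int_0^L\big(3w'y_x^2-w'''y^2\big)=w(L)u^2+2\int_0^Lg\,(wy)_x .
\ee
\end{lemma}

Since $\|z\|_{L^\infty}^2\le\|z\|_{L^2}\|z_x\|_{L^2}$ for $z\in H_0^1(0,L)$, we have, for all $L$ and $T$,
\be\label{interp}
\|z\|_{L^4(Q_T)}\le\|z\|_{X_T}\quad\mbox{ and }\quad\|z\|_{L^6(Q_T)}\le\|z\|_{X_T}.
\ee
In particular, $f(y)\in L^2(Q_T)$ when $y\in X_T$. A solution of \eqref{sys} is a solution of \eqref{lin} with $g=f(y)$, control $u$, and initial value $y_0$.

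\begin{lemma}\label{lem-NL}
For $y_0\in L^2(0,L)$ and $u\in L^2(0,T)$, system \eqref{sys} has a unique solution $y\in X_T$. Let $v$ be its output and set $E=\|y_0\|_{L^2}^2+\|u\|_{L^2(0,T)}^2$. Then
\be\label{energy}
\|y(t)\|_{L^2}^2+\int_0^tv^2=\|y_0\|_{L^2}^2+\int_0^tu^2\le E\qquad\mbox{for } 0\le t\le T,
\ee
and, for some $C$ depending only on $f$ and $L$,
\be\label{kato}
\iint_{Q_T}\big(y_x^2+y^4\big)\le LE+CT.
\ee
\end{lemma}

\section{A stationary state which attracts all solutions}\label{sect-Y}

In this section we work with a rescaled system. The interval is $(0,\ell)$, and the flux is
\be\label{hyp-eta}
f(s)=-2s^3+k(s),\qquad |k'(s)|\le\eta(1+s^2),\qquad |k''(s)|\le\eta(1+|s|).
\ee
We assume that $\ell\ge\ell_0$ and $\eta\le\eta_0\le10^{-3}$, where $\ell_0$ is a large absolute constant and $\eta_0$ a small one. All constants $C$ in this section are absolute. We write $\|\cdot\|$ for the norm of $L^2(0,\ell)$ and set $\cJ\phi=\phi(\ell-\cdot)$.

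\begin{lemma}\label{lem-Y}
There is $Y\in C^3([0,\ell])$ such that
$$
Y''+f(Y)=f(1),\qquad Y(0)=Y(\ell)=0,\qquad \cJ Y=Y,\qquad 0<Y<1\ \mbox{ in }(0,\ell),
$$
and $|Y'|\le\frac52(1-Y)$. Set
$$
P=\tfrac23Y^2-\tfrac{20}3YY'-\tfrac43Y'^2 .
$$
Then, for all $\zeta\in H^1_0(0,\ell)$,
\be\label{coercive}
\int_0^\ell\Big(3\zeta_x^2+\big(P-\tfrac14\big)\zeta^2\Big)\ge\frac1{100}\int_0^\ell\zeta_x^2+\frac13\int_0^\ell\zeta^2 .
\ee
\end{lemma}

\begin{proof}
Set $\mu(s)=f(s)-f(1)$. Since $|k'|\le2\eta$ on $[0,1]$, we have
\be\label{mu}
2(1-\eta)(1-s^3)\le\mu(s)\le(6+2\eta)(1-s)\qquad\mbox{for } 0\le s\le1.
\ee
For $M\in(0,1)$, solve $Y''=-\mu(Y)$ with $Y(\ell/2)=M$ and $Y'(\ell/2)=0$. The solution is even about $\ell/2$. It is concave until it first vanishes, which happens transversally at some distance $\xi(M)$ from $\ell/2$. The function $\xi$ is continuous. It tends to $0$ as $M\to0$, and it tends to $+\infty$ as $M\to1$ because $1$ is an equilibrium. We choose $M$ with $\xi(M)=\ell/2$. With $d=1-Y$, we get from \eqref{mu} that
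$$
Y'^2=2\int_Y^M\mu(s)\,ds\le(6+2\eta)d^2\le\tfrac{25}4d^2 .
$$

For $\zeta\in C_c^\infty(0,\ell)$, an integration by parts gives
$$
\int_0^\ell\Big(\zeta_x^2-\frac{\mu(Y)}Y\zeta^2\Big)=\int_0^\ell\Big(\zeta_x-\frac{Y'}Y\zeta\Big)^2\ge0 .
$$
By \eqref{mu},
$$
\frac{\mu(Y)}{Y}\ge2(1-\eta)\,d\,\Big(\frac1Y+1+Y\Big)\ge6(1-\eta)d .
$$
Hence, by density,
\be\label{hardy}
\int_0^\ell\zeta_x^2\ge6(1-\eta)\int_0^\ell d\,\zeta^2\qquad\mbox{for }\zeta\in H_0^1(0,\ell).
\ee
On the other hand, $Y^2=1-(1+Y)d$ and $|Y'|\le\frac52d$. Therefore
$$
P\ge\tfrac23-\Big(\tfrac23(1+Y)+\tfrac{50}3Y+\tfrac{25}3d\Big)d=\tfrac23-9(1+Y)d\ge\tfrac23-18d .
$$
We apply \eqref{hardy} to $(3-\frac1{100})\int\zeta_x^2$. Since
$$
6\big(3-\tfrac1{100}\big)(1-\eta)d+P-\tfrac14\ge\tfrac5{12}-\tfrac6{100}-18\eta\ge\tfrac13,
$$
we obtain \eqref{coercive}.
\end{proof}

The function $Y$ is a stationary solution associated with the constant control
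$$
u_*=Y'(\ell),\qquad|u_*|\le\tfrac52 .
$$

\begin{proposition}\label{pro-attr}
For every $y_0\in L^2(0,\ell)$, the solution with the control $u\equiv u_*$ satisfies
$$
\|y(t)-Y\|^2\le\frac{40\,e^{\ell}}{e^{t/5}-1}\qquad\mbox{for } t>0.
$$
In particular, $\|y(25\ell)-Y\|\le9e^{-2\ell}$.
\end{proposition}

\begin{proof}
The function $z=y-Y$ solves \eqref{lin} with zero control and $g=f(Y+z)-f(Y)$. Set
$$
\zeta=e^{x/2}z,\qquad\cE(t)=\int_0^\ell e^xz^2=\int_0^\ell\zeta^2 .
$$
We apply \eqref{mult} with $w=e^x$. First,
\be\label{disp}
\int_0^\ell e^x\big(3z_x^2-z^2\big)=\int_0^\ell\big(3\zeta_x^2-\tfrac14\zeta^2\big).
\ee
Next, let $\Gamma=\int_0^z\big(f(Y+s)-f(Y)\big)\,ds$. Then
$$
\Gamma_x=gz_x+Y'\int_0^z\big(f'(Y+s)-f'(Y)\big)\,ds\quad\mbox{ and }\quad zg-\Gamma=\int_0^zsf'(Y+s)\,ds .
$$
Integrating by parts, we find $2\int_0^\ell g\,(e^xz)_x=-\int_0^\ell e^xN$, where
$$
N=-2\int_0^zsf'(Y+s)\,ds+2Y'\int_0^z\big(f'(Y+s)-f'(Y)\big)\,ds .
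$$
By \eqref{hyp-eta}, the contribution of $k$ to $N$ is at most $C\eta z^2(1+z^2)$ in absolute value. The contribution of $-2s^3$ is
\be\label{square}
z^2\Big(6Y^2-12YY'+(8Y-4Y')z+3z^2\Big)=z^2\Big(P+3(z+p)^2\Big),\qquad p=\frac{4Y-2Y'}3 .
\ee
Since $|p|\le2$, we have $z^2\le2(z+p)^2+8$, and so $3(z+p)^2\ge\frac1{100}(z^2-8)$. For $\eta_0$ small, it follows that
$$
N\ge z^2\Big(P-\frac1{10}+\frac{z^2}{200}\Big).
$$
Combining this with \eqref{mult}, \eqref{disp}, and \eqref{coercive}, we get
$$
\cE'+\frac15\cE+\frac1{200}\int_0^\ell e^xz^4\le0 .
$$
The Cauchy--Schwarz inequality gives $\cE^2\le e^\ell\int_0^\ell e^xz^4$. Thus $\cE$ is non-increasing and, as long as it is positive,
$$
\Big(\frac1\cE\Big)'\ge\frac1{5\cE}+\frac{e^{-\ell}}{200}.
$$
Hence $1/\cE(t)\ge e^{-\ell}(e^{t/5}-1)/40$. The conclusion follows because $\|z\|^2\le\cE$.
\end{proof}

We next prove exact controllability near $Y$, on a neighborhood large enough to be matched with \Cref{pro-attr}.

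\begin{proposition}\label{pro-loc}
Let $\tau=8\ell$, and let $z_0,z_1\in L^2(0,\ell)$ have norm at most $9e^{-2\ell}$. There is a control $u$ which steers $Y+z_0$ to $Y+z_1$ in time $\tau$ and satisfies $\|u-u_*\|_{L^2(0,\tau)}\le1$.
\end{proposition}

\begin{proof}
We begin with the linearized equation
\be\label{linY}
z_t+z_{xxx}+\big(f'(Y)z\big)_x+g_x=0
\ee
with zero control. It is well posed by \Cref{lem-lin} and a contraction argument on short time intervals. We have
$$
2\int_0^\ell f'(Y)z\,(e^xz)_x=\int_0^\ell\big(f'(Y)-f''(Y)Y'\big)\zeta^2\le-\int_0^\ell(P-C\eta)\zeta^2,
$$
because $6Y^2-12YY'=P+3p^2$ by \eqref{square}. With the notation of the previous proof, and with $v$ the output of $z$, we derive from \eqref{mult}, \eqref{disp}, and \eqref{coercive} that
$$
\cE'+v^2+\frac1{100}\int_0^\ell\zeta_x^2+\frac14\int_0^\ell\zeta^2\le2\int_0^\ell g\,(e^xz)_x\le Ce^{\ell/2}\|g\|\,\|\zeta\|_{H^1}.
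$$
Since $\|z\|_{H^1}\le C\|\zeta\|_{H^1}$, this yields
\be\label{linY-est}
\|z\|_{X_\tau}+\|v\|_{L^2(0,\tau)}\le Ce^{\ell/2}\big(\|z(0)\|+\|g\|_{L^2(Q_\tau)}\big).
\ee
Denote by $S(t)\phi$ the solution with $g=0$ and $z(0)=\phi$, and by $\Lambda g$ the solution with source $g$ and $z(0)=0$. For $g=0$, the same differential inequality gives $\|S(t)\phi\|\le e^{\ell/2-t/8}\|\phi\|$. In particular, $S(\tau)$ has norm at most $1/2$.

For $\phi=(\phi_1,\phi_2)\in L^2(0,\ell)^2$, set
$$
(Z\phi)(t)=S(t)\phi_1+\cJ S(\tau-t)\phi_2 .
$$
Since $\cJ Y=Y$, reversal shows that $Z\phi$ solves \eqref{linY} with $g=0$. Its control is $-v_2(\tau-\cdot)$, where $v_2$ is the output of $S(\cdot)\phi_2$. Its values at the times $0$ and $\tau$ are
$$
(\phi_1,\cJ\phi_2)+\big(\cJ S(\tau)\phi_2,\,S(\tau)\phi_1\big).
$$
As a function of $\phi$, this is a unitary map plus an operator of norm at most $1/2$. It is therefore invertible, and its inverse has norm at most $2$.

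Set $R(z)=f(Y+z)-f(Y)-f'(Y)z$. Then $|\partial_zR|\le C(|z|+z^2)$. By \eqref{interp}, for $z$ and $\tilde z$ in the unit ball of $X_\tau$,
\be\label{R}
\|R(z)-R(\tilde z)\|_{L^2(Q_\tau)}\le C\big(\|z\|_{X_\tau}+\|\tilde z\|_{X_\tau}\big)\|z-\tilde z\|_{X_\tau}.
\ee
Let $B$ be the closed ball of $X_\tau$ with center $0$ and radius $e^{-5\ell/4}$. For $z\in B$, define
$$
\cG(z)=Z\phi+\Lambda R(z),
$$
where $\phi$ is the unique pair for which $\cG(z)(0)=z_0$ and $\cG(z)(\tau)=z_1$. By \eqref{linY-est} and \eqref{R}, both $\|\Lambda R(z)\|_{X_\tau}$ and the norm of $\phi$ are at most $Ce^{-2\ell}$. Hence
$$
\|\cG(z)\|_{X_\tau}+\|v_2\|_{L^2(0,\tau)}\le Ce^{-3\ell/2}.
$$
The same estimates, applied to differences, give
$$
\|\cG(z)-\cG(\tilde z)\|_{X_\tau}\le Ce^{\ell}e^{-5\ell/4}\|z-\tilde z\|_{X_\tau}.
$$
For $\ell_0$ large, $\cG$ is thus a contraction of $B$. If $z$ is its fixed point, then $Y+z$ solves the nonlinear system with the control $u=u_*-v_2(\tau-\cdot)$, and this control has the required properties.
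\end{proof}

\section{The cost of fast controls for arbitrary data - Proof of \Cref{thm1}}\label{sect-thm1}

Recall that $\beta=2$. We treat the upper bound first and the two lower bounds afterwards.

\medskip
\noindent{\it Step 1:} Proof of Assertion a). Set
$$
A=\sqrt{58L/T},\qquad\ell=AL,\qquad\tilde y(t,x)=A^{-1}y\big(t/A^3,x/A\big),\qquad\tilde u(t)=A^{-2}u\big(t/A^3\big).
$$
This transforms \eqref{sys} into the same system on $(0,58\ell)\times(0,\ell)$, with the flux $f_A(s)=A^{-3}f(As)$. The norms are related by
\be\label{scal}
\|y(0)\|_{L^2}^2=A\|\tilde y(0)\|_{L^2}^2,\qquad\|y(T)\|_{L^2}^2=A\|\tilde y(58\ell)\|_{L^2}^2,\qquad\|u\|_{L^2}^2=A\|\tilde u\|_{L^2}^2 .
\ee
By \eqref{hyp}, for each $\eta'>0$ there is $C_{\eta'}$ such that $|f''(s)+12s|\le\eta'|s|+C_{\eta'}$. Hence
$$
|f_A''(s)+12s|\le\eta'|s|+C_{\eta'}/A\quad\mbox{ and }\quad f_A'(0)=f'(0)/A^2 .
$$
It follows that $f_A$ satisfies \eqref{hyp-eta} with $\eta\le\eta_0$, and that $\ell\ge\ell_0$, provided that $T\le T_0(f,L)$.

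Let $\tilde y_0$ and $\tilde y_1$ be the rescaled data. We construct $\tilde u$ on three consecutive intervals.

On $(0,25\ell)$, we take $\tilde u=u_*$. By \Cref{pro-attr}, the state reached is $Y+z_0$ with $\|z_0\|_{L^2}\le9e^{-2\ell}$.

To define the control on the last interval $(33\ell,58\ell)$, let $\hat y$ be the solution on $(0,25\ell)$ with the initial state $\cJ\tilde y_1$ and the control $u_*$, and let $\hat v$ be its output. The reversal of $\hat y$ goes from $Y+z_1:=\cJ\hat y(25\ell)$ to $\tilde y_1$. Since $\cJ Y=Y$, \Cref{pro-attr} gives $\|z_1\|_{L^2}\le9e^{-2\ell}$. The control of this trajectory has the same norm as $\hat v$, and, by \eqref{energy},
$$
\|\hat v\|_{L^2}^2\le\|\tilde y_1\|_{L^2}^2+25\ell u_*^2 .
$$

On the middle interval $(25\ell,33\ell)$, we steer $Y+z_0$ to $Y+z_1$ by \Cref{pro-loc}.

The resulting control steers $\tilde y_0$ to $\tilde y_1$, and
$$
\|\tilde u\|_{L^2}^2\le\|\tilde y_1\|_{L^2}^2+50\ell u_*^2+\big(|u_*|\sqrt{8\ell}+1\big)^2\le\|\tilde y_1\|_{L^2}^2+400\ell .
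$$
Since $A\ell=58L^2/T$, we obtain \eqref{thm1-up} from \eqref{scal}.

\medskip
\noindent{\it Step 2:} Proof of Assertions b) and c). Let $y$ be a solution of \eqref{sys}, and let $E$ be as in \Cref{lem-NL}. By \eqref{energy} and \eqref{kato},
$$
\iint_{Q_T}|y|^3\le\Big(\iint_{Q_T}y^2\Big)^{1/2}\Big(\iint_{Q_T}y^4\Big)^{1/2}\le\sqrt{TL}\,E+CT\sqrt E .
$$
We have $|f(s)|\le3|s|^3+C$. Taking $\psi=\chi\in C_c^\infty(0,L)$ in \eqref{weak}, we deduce that
\be\label{test}
\Big|\int_0^L\big(y(T)-y_0\big)\chi\Big|\le3\|\chi'\|_{L^\infty}\sqrt{TL}\,E+CT\big(1+\sqrt E\big),
\ee
where $C$ depends only on $f$, $L$, and $\chi$.

If $y(T)=y_1\ne y_0$, we choose $\chi$ so that the left-hand side of \eqref{test} is positive. Then $E\ge cT^{-1/2}$ for small $T$, with $c>0$ independent of $T$ and $u$. This proves Assertion c).

For Assertion b), fix $\chi_0\in C_c^\infty(0,1)$ with $\|\chi_0\|_{L^2}=1$, and set
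$$
\chi=\chi_0(\cdot/L),\qquad\theta=\frac1{12\|\chi_0'\|_{L^\infty}},\qquad y_0=\theta\sqrt{L/T}\,\chi .
$$
Then $\|y_0\|_{L^2}^2=\theta^2L^2/T$. Suppose that $y(T)=0$ and $\|u\|_{L^2}^2\le\theta^2L^2/T$. Then $E\le2\theta^2L^2/T$, and \eqref{test} becomes
$$
\theta L^{3/2}T^{-1/2}\le\tfrac12\theta L^{3/2}T^{-1/2}+C\big(T+\sqrt T\big).
$$
This is impossible for $T\le T_0$, after decreasing $T_0$ if necessary. Hence \eqref{thm1-low} holds. \qed

\begin{remark}\rm
By \eqref{energy}, every control steering $y_0$ to $y_1$ satisfies $\|u\|_{L^2}^2\ge\|y_1\|_{L^2}^2-\|y_0\|_{L^2}^2$. The coefficient $1$ in front of $\|y_1\|_{L^2}^2$ in \eqref{thm1-up} is therefore optimal.
\end{remark}

\begin{remark}\rm
When $y_1=0$, the control constructed above depends on $y_0$ only on the middle interval, and only through a correction whose norm is at most $Ce^{-c/\sqrt T}$.
\end{remark}

\section{The cost of fast controls for a fixed datum - Proof of \Cref{thm2}}\label{sect-thm2}

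The upper bound in \eqref{thm2-cl} follows from \Cref{thm1}. For the lower bound, we write
$$
f(s)=as-6ms^2-2s^3\qquad\mbox{with } a,m\in\mR.
$$
We denote by $|\cdot|$ the Euclidean norm on $\mC^2$ and the associated matrix norm. For an interval $I$, we set
$$
\osc_Ig=\inf_{c\in\mR}\|g-c\|_{L^1(I)},\qquad n_1(I)=\|\varphi\|_{L^1(I)},\qquad n_2(I)=n_1(I)+2|m||I| .
$$
The proof has five steps.

\medskip
\noindent{\it Step 1:} Choice of an interval. We claim that there is $I=[x_1,x_2]\subset(0,L)$ such that
\be\label{choice}
n_1(I)n_2(I)\le\tfrac14\quad\mbox{ and }\quad\osc_I\varphi>2n_1(I)^2n_2(I).
\ee
Let $\nu(I)=\int_I(1+\varphi^2)$. Then $n_j(I)\le C(|I|\nu(I))^{1/2}$ for $j=1,2$, so the first condition holds on all short intervals. Suppose that the second one fails on all of them, and set $\varphi_h(x)=h^{-1}\int_x^{x+h}\varphi$. For small $h$,
$$
|\varphi_h(x+h)-\varphi_h(x)|\le h^{-1}\osc_{[x,x+2h]}\varphi\le Ch^{1/2}\nu\big([x,x+2h]\big)^{3/2}.
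$$
Let $x<x'$ be Lebesgue points of $\varphi$, and take $h=(x'-x)/j$ with $j$ a large integer. Summing the last inequality over $x,x+h,\dots,x'-h$, we get $|\varphi_h(x')-\varphi_h(x)|\le Ch^{1/2}\nu((0,L))^{3/2}$. Letting $j\to\infty$, we find that $\varphi$ is constant, a contradiction.

We fix $I$ satisfying \eqref{choice}, and write $n_j=n_j(I)$ and $\lambda=x_2-x_1$. We then fix $\delta\in(0,\lambda)$ so small that $J=[x_1+\delta/2,x_2-\delta/2]$ satisfies
\be\label{choice2}
\osc_J\varphi>2n_1^2n_2 .
\ee

Let $\theta\in(0,1)$ be a small constant, to be fixed in Step 3, and set $\rho=\theta/\sqrt T$. We take $T$ so small that $\rho\ge1$. Let $0<\eps\le1$, and let $y$ be a solution of \eqref{sys} with
\be\label{contra}
y(0)=\eps\varphi,\qquad y(T)=0,\qquad E=\|\eps\varphi\|_{L^2}^2+\|u\|_{L^2}^2\le\rho^2 .
\ee
We shall show that $\eps\le Ce^{-\delta\rho/10}$ when $T$ is small. Below, $C$ denotes a constant depending only on $f$, $L$, $\varphi$, $I$, and $\delta$.

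\medskip
\noindent{\it Step 2:} The Lax pair. For a smooth function $q(t,x)$ and for $\kappa\in\mC$, set $r=q+2m$ and
$$
\sigma=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad U=\begin{pmatrix}\kappa&q\\r&-\kappa\end{pmatrix},\qquad V=-q_{xx}\sigma+V_0,
$$
where
$$
V_0=\begin{pmatrix}-4\kappa^3+2\kappa qr+2mq_x&-4\kappa^2q-2\kappa q_x+2q^2r\\[4pt]-4\kappa^2r+2\kappa q_x+2qr^2&4\kappa^3-2\kappa qr-2mq_x\end{pmatrix}-aU .
$$
This is the pair of \cite{AKNS74}. Since $f'(q)=a-6qr$, a direct computation gives
\be\label{zc}
U_t-V_x+[U,V]=\big(q_t+q_{xxx}+f(q)_x\big)\sigma .
\ee
We also have
\be\label{UV}
|U|\le|\kappa|+|q|+2|m|,\qquad|V_0|\le C\big((1+|\kappa|)|q_x|+1+|q|^3+|\kappa|^3\big).
\ee

As $y$ is not smooth, we take $q=\varrho_n*y$ on $[0,T]\times I$, where $(\varrho_n)$ is a sequence of nonnegative mollifiers in $x$ and $n$ is large. Then $q$ belongs to $H^1((0,T);C^j(I))$ for all $j$, and
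$$
q_t+q_{xxx}+f(q)_x=-\partial_xe_n,\qquad e_n=\varrho_n*f(y)-f(q).
$$
Since $y\in L^6(Q_T)$, we have $e_n\to0$ in $L^2((0,T)\times I)$. With $\widetilde V=V-e_n\sigma$, identity \eqref{zc} becomes
$$
U_t-\widetilde V_x+[U,\widetilde V]=-e_n[U,\sigma].
$$
Define an invertible matrix $\Psi(t,x,\kappa)$, entire in $\kappa$, by
$$
\Psi(0,x_1)=\mathrm{Id},\qquad\Psi_t=\widetilde V\Psi\ \mbox{ on } x=x_1,\qquad\Psi_x=U\Psi\ \mbox{ in } [0,T]\times I .
$$
The matrix $\cR=\Psi_t\Psi^{-1}-\widetilde V$ vanishes on $x=x_1$ and satisfies $\cR_x=[U,\cR]-e_n[U,\sigma]$. The norms $\|q(t)\|_{L^2(I)}$ are bounded independently of $n$ and $t$. Gronwall's inequality in $x$ therefore gives
\be\label{Psit}
\Psi_t=(V+W_n)\Psi,\qquad\lim_{n\to\infty}\ \sup_{|\kappa|\le2\rho}\|W_n\|_{L^1((0,T)\times I)}=0 .
\ee
We take $n$ so large that this supremum is at most $1$, and that $\|q(0)\|_{L^1(I)}\|r(0)\|_{L^1(I)}\le1/2$. The latter is possible by \eqref{choice}.

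\medskip
\noindent{\it Step 3:} Growth of the transfer matrices in time. For $j=1,2$, set
$$
\Phi_j(\kappa)=\Psi(T,x_j,\kappa)\Psi(0,x_j,\kappa)^{-1}.
$$
We claim that, if $\theta$ is small enough,
\be\label{Phi}
|\Phi_j(\kappa)|+|\Phi_j(\kappa)^{-1}|\le Ce^{\delta\rho/20}\qquad\mbox{for }|\kappa|\le2\rho .
\ee

Let $\xi\in\mC^2\setminus\{0\}$, $\psi=\Psi\xi$, and $\omega=\psi/|\psi|$. Then $|\partial_x\log|\psi||\le|U|$ and $|\omega_x|\le2|U|$. Fix $\chi_j\in C_c^\infty(x_1,x_2)$, nonnegative, of integral $1$, and supported within distance $\delta/100$ of $x_j$. By \eqref{Psit},
$$
\frac{d}{dt}\int_I\chi_j\log|\psi|=\int_I\chi_j\,\Re\big\langle(-q_{xx}\sigma+V_0+W_n)\omega,\omega\big\rangle .
$$
We integrate the term containing $q_{xx}$ by parts once and use \eqref{UV}. This yields
\be\label{log}
\Big|\frac{d}{dt}\int_I\chi_j\log|\psi|\Big|\le C\int_I\Big(|q_x|\big(1+|\kappa|+|q|\big)+1+|q|^3+|\kappa|^3+|W_n|\Big).
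\ee
Mollification does not increase $L^p$ norms. By \eqref{energy}, \eqref{kato}, and \eqref{contra}, we have on $(0,T)\times I$
$$
\iint q^2\le T\rho^2=\theta^2\quad\mbox{ and }\quad\iint\big(q_x^2+q^4\big)\le C\rho^2 .
$$
For $|\kappa|\le2\rho$, the Cauchy--Schwarz inequality then gives
$$
(1+|\kappa|)\iint|q_x|\le C\theta\rho,\qquad\iint\big(|q||q_x|+|q|^3\big)\le C\theta\rho,\qquad T\big(1+|\kappa|^3\big)\le C\theta^2\rho .
$$
The time integral of the right-hand side of \eqref{log} is thus at most $C_1\theta\rho+C$, where $C_1$ does not depend on $\theta$. We fix $\theta$ with $C_1\theta\le\delta/100$.

At the times $t=0$ and $t=T$, we have $\|q(t)\|_{L^1(I)}\le\|\varphi\|_{L^1(0,L)}$. At these two times, therefore,
$$
\Big|\log|\psi(t,x_j)|-\int_I\chi_j\log|\psi(t,\cdot)|\Big|\le\frac{\delta}{100}|\kappa|+C .
$$
Adding the three contributions, we obtain
$$
\big|\log|\psi(T,x_j)|-\log|\psi(0,x_j)|\big|\le\frac{4\delta\rho}{100}+\frac{\delta\rho}{100}+C .
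$$
Since $\xi$ is arbitrary, \eqref{Phi} follows.

\medskip
\noindent{\it Step 4:} Two representations of a scattering coefficient. Set $M(t)=\Psi(t,x_2)\Psi(t,x_1)^{-1}$, and let $b(\kappa)$ be the upper right entry of $M(0)$. By the definitions,
$$
M(0)=\Phi_2^{-1}M(T)\Phi_1 .
$$
Since $q(T)=0$, the matrix $U_T=U(T,\cdot)$ is constant in $x$ and $U_T^2=\kappa^2\,\mathrm{Id}$. Hence
$$
2\kappa M(T)=e^{\lambda\kappa}(\kappa\,\mathrm{Id}+U_T)+e^{-\lambda\kappa}(\kappa\,\mathrm{Id}-U_T).
$$
In view of \eqref{Phi}, there are entire functions $B_\pm$ such that
\be\label{rep1}
\kappa b(\kappa)=e^{\lambda\kappa}B_+(\kappa)+e^{-\lambda\kappa}B_-(\kappa),\qquad|B_\pm(\kappa)|\le C\rho\,e^{\delta\rho/10}\ \mbox{ for }|\kappa|\le2\rho .
\ee

On the other hand, let $q_0=q(0,\cdot)$ and $r_0=r(0,\cdot)$ on $I$. Picard iteration of $\Psi_x=U\Psi$ at time $0$ gives
$$
b(\kappa)=\sum_{j\ge0}\int_{x_1<s_1<\dots<s_{2j+1}<x_2}e^{\kappa(x_1+x_2-2(s_1-s_2+\dots+s_{2j+1}))}\,q_0(s_1)r_0(s_2)\cdots q_0(s_{2j+1})\,ds .
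$$
The alternating sum $s_1-s_2+\dots+s_{2j+1}$ lies in $I$. Using it as one of the variables of integration, we get
\be\label{rep2}
b(\kappa)=\int_Ie^{\kappa(x_1+x_2-2x)}K(x)\,dx
\ee
for a real function $K\in L^1(I)$. The term $j=0$ contributes $q_0$ to $K$, so that
\be\label{K}
\|K-q_0\|_{L^1(I)}\le\sum_{j\ge1}\|q_0\|_{L^1(I)}^{j+1}\|r_0\|_{L^1(I)}^j\le2\|q_0\|_{L^1(I)}^2\|r_0\|_{L^1(I)}.
\ee
In particular, $|b|\le C$ on the imaginary axis.

\medskip
\noindent{\it Step 5:} Conclusion. Extend $K$ by zero outside $I$, and set
$$
\gamma=\delta/\rho,\qquad G_\gamma(x)=(\pi\gamma)^{-1/2}e^{-x^2/\gamma}.
$$
Let $x\in J$ and $s=x_1+x_2-2x$, so that $|s|\le\lambda-\delta$. By \eqref{rep2},
$$
(K*G_\gamma)'(x)=\frac2{\pi i}\int_{i\mR}\kappa b(\kappa)\,e^{-s\kappa+\gamma\kappa^2}\,d\kappa .
$$
The part of the integral where $|\kappa|\ge\rho$ is at most $C\gamma^{-1}e^{-\delta\rho}$ in modulus.

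On the segment $[-i\rho,i\rho]$ we use \eqref{rep1}. For the term containing $B_+$, we replace the segment by the other three sides of the rectangle
$$
\big\{-\rho/2\le\Re\kappa\le0,\ |\Im\kappa|\le\rho\big\}.
$$
The modulus of $e^{(\lambda-s)\kappa+\gamma\kappa^2}$ is at most $e^{-\delta\rho/2+\delta\rho/4}$ on the vertical side and at most $e^{-3\delta\rho/4}$ on the horizontal sides. For the term containing $B_-$, we use the symmetric rectangle in the right half-plane. Both rectangles lie in $\{|\kappa|\le2\rho\}$. Consequently,
$$
\sup_J|(K*G_\gamma)'|\le C\rho^2e^{\delta\rho/10-\delta\rho/4}\le Ce^{-\delta\rho/10}.
$$

Since $\osc_J$ is a seminorm dominated by the $L^1$ norm, it follows from \eqref{K} that
$$
\osc_J\big((q_0\mathbf 1_I)*G_\gamma\big)\le2\|q_0\|_{L^1(I)}^2\|r_0\|_{L^1(I)}+Ce^{-\delta\rho/10}.
$$
We let $n\to\infty$. Then $q_0\to\eps\varphi$ in $L^1(I)$, and, because $\eps\le1$,
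$$
\eps\Big(\osc_J\big((\varphi\mathbf 1_I)*G_\gamma\big)-2n_1^2n_2\Big)\le Ce^{-\delta\rho/10}.
$$
As $T\to0$, we have $\gamma\to0$, and the expression in parentheses tends to a positive limit by \eqref{choice2}. For small $T$, therefore, \eqref{contra} implies $\eps\le Ce^{-\delta\theta/(10\sqrt T)}$.

Take $c=\min\{\theta/2,\delta\theta/20\}$. If $T$ is small and $e^{-c/\sqrt T}\le\eps\le1$, then \eqref{contra} cannot hold. Every control steering $\eps\varphi$ to $0$ thus satisfies
$$
\|u\|_{L^2}^2>\frac{\theta^2}T-\|\varphi\|_{L^2}^2\ge\frac{c^2}T .
$$
This proves the lower bound in \eqref{thm2-cl}. \qed

\begin{remark}\rm
Reversal and \eqref{energy} give
$$
\cC(T;0,y_1)^2=\|y_1\|_{L^2}^2+\cC\big(T;y_1(L-\cdot),0\big)^2 .
$$
For polynomial $f$, the cost of reaching a fixed nonconstant target from rest is therefore also of exact order $T^{-1/2}$. For general $f$ and a fixed pair of distinct states, \Cref{thm1} places the cost between the orders $T^{-1/4}$ and $T^{-1/2}$. We do not know its exact order in that generality.
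\end{remark}

\appendix

\section{Proofs of \Cref{lem-lin,lem-NL}}

The arguments are standard; compare \cite{Rosier97,RZ06}. We include them because we need sources in divergence form and the identity \eqref{mult}.

\subsection{Proof of \Cref{lem-lin}}
The operator $-\partial_x^3$ with the domain $\{\phi\in H^3;\ \phi(0)=\phi(L)=\phi'(L)=0\}$ is closed, densely defined, and dissipative, and its adjoint is dissipative. It thus generates a contraction semigroup.

Assume first that $y_0$, $u$, and $g$ are smooth and compactly supported. After subtracting the lifting $u(t)x(x-L)/L$, the semigroup gives a solution in $C^1([0,T];L^2)\cap C([0,T];H^3)$. Integrations by parts yield \eqref{weak} and \eqref{mult} with $v=y_x(\cdot,0)$. The choice $w=L+x$ and the Poincar\'e inequality give \eqref{lin-est}. For general data, existence, \eqref{lin-est}, and the time-integrated form of \eqref{mult} follow by density.

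For uniqueness, assume that $y_0$, $u$, and $g$ vanish. Given $h\in C_c^\infty(Q_T)$, reversal of the construction above gives a test function $\psi$ with
$$
\psi_t+\psi_{xxx}=h,\qquad\psi(T,\cdot)=0,\qquad\psi_x(\cdot,0)=0 .
$$
Then \eqref{weak} reads $\iint yh=0$. Hence $y=0$, and \eqref{weak} then gives $v=0$. \qed

\subsection{Proof of \Cref{lem-NL}}
By \eqref{hyp}, $|f'(s)|\le C(1+s^2)$. H\"older's inequality gives
$$
\|f(y)-f(z)\|_{L^2(Q_\tau)}\le C\Big(\tau^{1/3}+\|y\|_{L^6(Q_\tau)}^2+\|z\|_{L^6(Q_\tau)}^2\Big)\|y-z\|_{L^6(Q_\tau)}.
$$
Consider the map which sends $y$ to the solution of \eqref{lin} with the data $y_0$, $u$, and $g=f(y)$. By \eqref{lin-est} and \eqref{interp}, it is Lipschitz with constant $1/2$ on a small fixed ball of $L^6(Q_\tau)$ when $\tau$ is small. The image of $0$ has a norm in $L^6(Q_\tau)$ which tends to $0$ with $\tau$. For small $\tau$, the map is therefore a contraction of this ball, and we obtain a local solution in $X_\tau$. The same estimate on short intervals gives uniqueness.

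Let $F(s)=\int_0^sf$. For $g=f(y)$, we have
$$
2\int_0^Lg\,(wy)_x=2\int_0^Lw'\big(yf(y)-F(y)\big).
$$
Taking $w=1$ in \eqref{mult} gives \eqref{energy}. Since $\beta=2$, we have $2(F(s)-sf(s))\sim3s^4$ at infinity, so this function is bounded below by $s^4-C$. Taking $w=x$ then gives \eqref{kato}.

These two estimates and \eqref{interp} show that $f(y)\in L^2(Q_{T^*})$, where $T^*\le T$ is the maximal time of existence. By \Cref{lem-lin}, $y\in X_{T^*}$. If $T^*<T$, the solution could be continued, so $T^*=T$. \qed

\end{document}
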